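# Optimal coresets for kernel density estimates in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite subset of $\mathbb R^d$ has kernel discrepancy $O(\sqrt d)$ for the Gaussian, Laplacian and Matérn kernels. The bound does not depend on the number of points, their diameter or the bandwidth. Consequently the worst-case size of an $\varepsilon$-coreset for these kernel density estimates is $\Theta(\min\{\sqrt d/\varepsilon,\varepsilon^{-2}\})$. For these kernels this settles a problem of Phillips and Tai.

## 1. Introduction

The kernel density estimate of a finite set $P\subset\mathbb R^d$ is
$$\mathrm{KDE}_P(x)=\frac1{|P|}\sum_{p\in P}k(x-p).$$
It is the kernel mean embedding of the uniform measure on $P$. A nonempty subset $Q\subset P$ is an *$\varepsilon$-coreset* if $\|\mathrm{KDE}_P-\mathrm{KDE}_Q\|_\infty\le\varepsilon$. Let $s_k(d,\varepsilon)$ be the least $s$ such that every finite $P\subset\mathbb R^d$ has an $\varepsilon$-coreset of size at most $s$.

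### Previous results

- Phillips and Tai [2] proved the upper bound $O(\sqrt{d\log(1/\varepsilon)}/\varepsilon)$ and the lower bound $\Omega(\min\{\sqrt d/\varepsilon,\varepsilon^{-2}\})$ for a wide class of kernels. They posed the problem of closing the gap.
- Karnin and Liberty [3] obtained $O(\sqrt d/\varepsilon)$ for the Gaussian kernel when data and queries lie in a region of constant diameter.
- Tai [4] obtained $O_d(1/\varepsilon)$ for the Gaussian kernel, with a constant exponential in $d$.
- Bozzai and Rothvoss [5] obtained discrepancy $O(\sqrt{d\log(r+\log n)})$ for $n$ points in a ball of radius $r$, for the Gaussian and Laplacian kernels. For the Laplacian kernel and arbitrary data they obtained coresets of size $2^{O(d)}\varepsilon^{-1}\sqrt{\log\log(1/\varepsilon)}$.

In September 2026, Cohen [6] listed two problems as open: Gaussian discrepancy $O(\sqrt d)$, and bounded Laplacian discrepancy in fixed dimension. We resolve both.

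### New results

Let $k(z)=\int e^{-t|z|^2}\nu(dt)$, where $\nu$ is a probability measure on $(0,\infty)$. Call $k$ *admissible* in either of two cases.

- **(G)** $k$ is Gaussian. By rescaling we take $k(z)=e^{-|z|^2/2}$.
- **(M)** $\nu$ has a density such that $e^{At}\nu(t)$ is nondecreasing for some $A\ge1$, and $\int t^\zeta\,\nu(dt)<\infty$ for some $\zeta\in(0,1]$.

Case (M) includes the Laplacian kernel $e^{-|z|}$ and every Matérn kernel of fixed smoothness, for which $\nu(t)\propto t^{-s-1}e^{-b/t}$. It also includes $(1+|z|^2)^{-s}$ for $s\ge1$, for which $\nu(t)\propto t^{s-1}e^{-t}$.

**Theorem 1.** For every admissible $k$ there is a constant $C$ with the following property. For all $d,n$ and all $p_1,\dots,p_n\in\mathbb R^d$ there are signs $\sigma_i\in\{\pm1\}$ such that
$$\Big|\sum_i\sigma_i\Big|\le1,\qquad \sup_{x\in\mathbb R^d}\Big|\sum_i\sigma_ik(x-p_i)\Big|\le C\sqrt d .$$

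**Theorem 2.** For every admissible $k$, all $d\ge1$ and all $\varepsilon\in(0,1)$,
$$s_k(d,\varepsilon)=\Theta\big(\min\{\sqrt d/\varepsilon,\ \varepsilon^{-2}\}\big),$$
with constants depending only on $k$.

The order $\sqrt d$ in Theorem 1 is optimal (Section 7). By rescaling, the constants do not depend on the bandwidth. The exponential kernel on the sphere and the Hellinger kernel on the simplex are restrictions of Gaussian kernels. They therefore also have coresets of size $O(\sqrt d/\varepsilon)$, which removes the bandwidth factor in [5]. Our proof establishes existence, and we do not claim a polynomial-time algorithm.

### Method

One step of our proof resembles an argument of Tolstikhin, Sriperumbudur and Muandet [1, Proposition 3]. They use Bochner's representation to bound from below the curvature of a kernel quadratic form along translations. This turns a question about embeddings into one about Euclidean locations, where packing and testing arguments apply.

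We study the quadratic form of kernel ridge regression. Wherever the ridge weights have large norm, that form is curved in almost every direction (Section 3). A decoding argument shows that such locations have small packing numbers (Section 4). We then round the points one at a time, passing each rounding error to the remaining points by ridge regression (Section 6). The remaining errors are controlled by an extension of the balancing lemma behind the recent proof of the Komlós conjecture [7, 8] (Section 5).

**Conventions.** Constants $C$ depend only on $k$, and $\delta$ always lies in $(0,1/2]$. A *cell* is a cube $j+[0,1)^d$ with $j\in\mathbb Z^d$. For $S\subset\mathbb R^d$, let $\mathcal N(S)$ be the maximum, over all cells, of the number of unit balls needed to cover the part of $S$ in that cell. We often use that a ball of radius $r$ can be covered by $(1+2r/s)^d$ balls of radius $s$. In case (G) we assume that $d$ exceeds a large absolute constant, which we may do by embedding $\mathbb R^d$ in a larger space.

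## 2. Feature maps

Let $H$ be the reproducing kernel Hilbert space of $k$, and let $\Phi_x=k(\cdot-x)$.

**Lemma 3.** There is $B\ge1$, depending only on $k$, such that for every $\delta$:

(a) $\|\Phi_x-\Phi_y\|\le\delta$ if $|x-y|\le\delta^B$, and $k(x-y)\le\delta$ if $|x-y|\ge\delta^{-B}$.

(b) There are $\Phi^\delta_x\in H$ with $\|\Phi_x^\delta-\Phi_x\|\le\delta$ and
$$\sum_{\text{cells }c}\ \sup_{x\in c}\,\langle h,\Phi_x^\delta\rangle^2\le\delta^{-Bd}\|h\|^2\qquad(h\in H).$$

*Proof.* Part (a) is clear in case (G). In case (M), $\nu(t+s)\ge e^{-A}\nu(t)$ for $s\in[0,1]$, so $\nu\le e^A$. Hence $k(z)\le e^A|z|^{-2}$. Also $1-k(z)\le C|z|^{2\zeta}$, and (a) follows.

For (b), put $t_0=1/2$ in case (G) and $t_0=e^{-A}\delta^2$ in case (M). Let $k^\delta(z)=\int_{t\ge t_0}e^{-t|z|^2}\nu(dt)$. Both $k^\delta$ and $k-k^\delta$ are positive definite. So there is an operator $0\preceq P\preceq I$ on $H$ with $\langle\Phi_x,P\Phi_y\rangle=k^\delta(x-y)$. Set $\Phi_x^\delta=P\Phi_x$. Then $\|\Phi_x-\Phi_x^\delta\|^2\le1-k^\delta(0)\le\delta^2$.

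Choose one point in each of finitely many cells. The Gram matrix of the corresponding $\Phi^\delta_x$ is at most $(k^\delta(x-y))_{x,y}$ in the positive semidefinite order. The latter matrix has nonnegative entries and row sums at most
$$\Big(\sum_{m\in\mathbb Z}e^{-t_0(|m|-1)_+^2}\Big)^d\le\big(3+\sqrt{\pi/t_0}\big)^d .$$
This bounds its operator norm and proves (b). ∎

Write $k(z)=\int\cos\langle w,z\rangle\,\gamma(w)\,dw$, where $\gamma$ is a probability density. We run ridge regression with an auxiliary spectral density $\rho\ge\gamma$. Its kernel $\kappa(z)=\int\cos\langle w,z\rangle\rho(w)\,dw$ will satisfy
$$(A+|z|^2)\,\kappa(z)\ \text{ is positive definite.}\tag{1}$$

**Case (M).** Take $\rho=\gamma$. Write $e^{At}\nu(t)=\mu([0,t])$ almost everywhere, for a positive measure $\mu$. Fubini's theorem gives $(A+|z|^2)k(z)=\int e^{-s(A+|z|^2)}\mu(ds)$, which proves (1).

**Case (G).** Put $D=d+d^{2/3}$ and $A=d^{2/3}+2$. Let $\rho=(2\pi)^{-d/2}e^{-u}$, where
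$$u(w)=\begin{cases}|w|^2/2,&|w|^2\le D,\\ \frac D2\big(1+\log(|w|^2/D)\big),&|w|^2>D.\end{cases}$$
Then $\rho\ge\gamma$, the gradient $\nabla u$ is bounded and Lipschitz, and $\nabla^2u\preceq I$. The quantity $\Delta\rho/\rho=|\nabla u|^2-\Delta u$ equals $|w|^2-d$ in the first region and $D(D-d+2)/|w|^2$ in the second. Hence $A\rho-\Delta\rho\ge0$, and taking Fourier transforms gives (1).

The mass added to $\gamma$ is tiny. Let $\chi$ be the density of the norm of a standard Gaussian vector in $\mathbb R^d$. It satisfies $\chi(r)\le Ce^{-(r-\sqrt d)^2/2}$ for $r\ge\sqrt d$, so
$$\tau:=\int_{|w|^2>D}|w|^2\rho\,dw=\frac{\chi(\sqrt D)D^{3/2}}{D-d-2}\le Cd^{3/2}e^{-d^{1/3}/18}\le\frac1{81d^2}.\tag{2}$$

In both cases, let $\mathcal H=L^2(\rho;\mathbb C)$ with the real inner product $\operatorname{Re}\int f\bar g\rho$. Define
$$\Psi_x(w)=e^{i\langle w,x\rangle},\qquad q_x=(\gamma/\rho)\Psi_x .$$
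Then $\|\Psi_x\|^2\le2$, $\langle\Psi_x,\Psi_y\rangle=\kappa(x-y)$ and $\langle q_x,\Psi_y\rangle=k(x-y)$. Since $\gamma^2/\rho\le\gamma$, there is a linear contraction $\iota:H\to\mathcal H$ with $\iota\Phi_x=q_x$.

## 3. Ridge weights are small outside a thin set

Fix $\Lambda=10^6$. For a finite multiset $Q\subset\mathbb R^d$, let $Y:\mathbb R^Q\to\mathcal H$ have columns $\Psi_p/\sqrt\Lambda$. Put
$$T=YY^*,\qquad R=(I+T)^{-1},\qquad W=Y^*R=(I+Y^*Y)^{-1}Y^*,$$
$$V_Q(x)=|Wq_x|^2=\langle q_x,RTR\,q_x\rangle .$$
Since $RTR\preceq I/4$, we have $\|W\|\le1/2$.

**Proposition 4.** For every $Q$ and $\delta$, $\ \mathcal N(\{V_Q\ge\delta\})\le\delta^{-Cd}$.

A whole cell needs $d^{\Theta(d)}$ unit balls, so for fixed $\delta$ the proposition saves a factor $\log d$ in the exponent.

Fix $x$. Put $g=R\Psi_x$, $\varphi(y)=\langle g,\Psi_y\rangle$ and $\alpha_p=\varphi(p)/\Lambda$. Then $g=\Psi_x-\sum_{p\in Q}\alpha_p\Psi_p$. Define a positive semidefinite $d\times d$ matrix $E(x)$ by
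$$v^\top E(x)v=\Lambda\sum_p\alpha_p^2\langle v,p-x\rangle^2+\Big\|\sum_p\alpha_p\langle v,p-x\rangle\Psi_p\Big\|^2 .$$
The next computation is an analogue of the IMS localization formula for Schrödinger operators.

**Lemma 5.** $\operatorname{tr}E(x)\le A\|g\|^2/2$.

*Proof.* Translations act isometrically on $\mathcal H$, so assume $x=0$. Write $g=\sum_ym_y\Psi_y$, with coefficient $1$ at the origin and $-\alpha_p$ at $p\in Q$. By (1),
$$\begin{aligned}0&\le\sum_{y,y'}m_ym_{y'}(A+|y-y'|^2)\kappa(y-y')\\&=A\|g\|^2+2\sum_ym_y|y|^2\varphi(y)-2\sum_{j=1}^d\Big\|\sum_ym_yy_j\Psi_y\Big\|^2\\&=A\|g\|^2-2\operatorname{tr}E(0).\qquad∎\end{aligned}$$

### Proof of Proposition 4 in case (M)

Here $q_x=\Psi_x$, $\|g\|\le1$ and $W\Psi_x=\sqrt\Lambda\,(\alpha_p)_p$. Put $r=\sqrt{A/\delta}$, and let $\mathbf 1_x$ be the projection of $\mathbb R^Q$ onto the coordinates $p$ with $|p-x|\le r$. By Lemma 5, the other coordinates contribute at most $\delta/2$ to $V_Q(x)$. So $V_Q(x)\ge\delta$ implies $|\mathbf 1_xW\Psi_x|\ge\sqrt{\delta/2}$.

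Fix a cell with centre $x_0$. We claim that there is an orthogonal projection $\Pi$ of rank at most $\delta^{-Cd}$ with $\|\Psi_x-\Pi\Psi_x\|\le\sqrt\delta/2$ throughout the cell.

Since $\rho$ is the $\nu$-mixture of the laws $N(0,2tI)$, Markov's inequality shows that $\{|w|^2>\Omega d\}$ has mass at most $C\Omega^{-\zeta}$. Off this set, $|\langle w,x-x_0\rangle|\le d\sqrt\Omega$. There the Taylor polynomial of $e^{i\langle w,x-x_0\rangle}$ of degree less than $m=\lceil6d\sqrt\Omega\rceil$ has error at most $2^{-m}$. Take $\Omega=C\delta^{-1/\zeta}$ with $C$ large, and project onto the real span of
$$e^{i\langle w,x_0\rangle}(iw)^\beta\,\mathbf 1\{|w|^2\le\Omega d\},\qquad|\beta|<m .$$
The rank is at most $\binom{m+d}{d}\le(C\sqrt\Omega)^d$, which proves the claim.

Let $X$ be a maximal subset of $\{V_Q\ge\delta\}$ in the cell with pairwise distances greater than $2r$. For $x\in X$,
$$|\mathbf 1_xW\Pi\Psi_x|\ge\sqrt{\delta/2}-\sqrt\delta/4\ge\sqrt\delta/3 .$$
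The projections $\mathbf 1_x$, $x\in X$, are mutually orthogonal. Therefore
$$|X|\,\delta/9\le\sum_{x\in X}\|\mathbf 1_xW\Pi\|_{\rm HS}^2\le\operatorname{rank}\Pi .$$
The balls of radius $2r$ around $X$ cover the level set in the cell, and each is covered by $(1+4r)^d$ unit balls. ∎

### The curvature inequality in case (G)

In case (G) the constant $A$ grows with $d$, so a different argument is needed. For a self-adjoint operator $F$ on $H$, define the symmetric matrix $M_F(x)$ by
$$v^\top M_F(x)v=\langle\partial_v\Phi_x,F\partial_v\Phi_x\rangle-|v|^2\langle\Phi_x,F\Phi_x\rangle .$$

**Lemma 6.** For $F=\iota^*R\iota$ and every $x$,
$$M_F(x)\succeq(V_Q(x)-1/d)\,I-E(x).$$

*Proof.* Assume $x=0$ and $|v|=1$. Let $\Psi'$ be the derivative of $y\mapsto\Psi_y$ at $0$ in direction $v$. With derivatives now taken in $w$, put
$$f=-i\,\partial_v(g\rho)/\rho=-i(\partial_vg-g\,\partial_vu).$$
Since $g$ is a trigonometric polynomial, integration by parts gives
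$$\langle f,\Psi_y\rangle=\langle v,y\rangle\varphi(y),\qquad\|f\|^2=\|\partial_vg\|^2+\int|g|^2(\partial_v^2u)\,\rho .$$
The first identity gives $\langle f,\Psi'\rangle=\varphi(0)$. The two together, with $\partial_v^2u\le1$, give
$$\langle f,(I+T)f\rangle\le\|g\|^2+v^\top E(0)v .$$
We also have
$$\langle\Psi',R\Psi'\rangle\ge2\langle f,\Psi'\rangle-\langle f,(I+T)f\rangle,\qquad \varphi(0)=\langle\Psi_0,R\Psi_0\rangle=\|g\|^2+\langle g,Tg\rangle.$$
Combining these,
$$\langle\Psi',R\Psi'\rangle-\langle\Psi_0,R\Psi_0\rangle\ge\langle\Psi_0,RTR\,\Psi_0\rangle-v^\top E(0)v .$$
Replacing $\Psi_0$ and $\Psi'$ by $q_0$ and its directional derivative moves each vector by at most $\sqrt\tau$. Each of the three inner products changes by at most $3\sqrt\tau$, and $9\sqrt\tau\le1/d$ by (2). ∎

The next lemma is proved in Section 4.

**Lemma 7.** Let $k$ be Gaussian and let $F$ be self-adjoint with $\|F\|\le1$. Let $S$ be the set of $x$ at which at most $m$ eigenvalues of $M_F(x)$ are smaller than $\delta$. Then
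$$\mathcal N(S)\le\exp\big(Cd\log(1/\delta)+C\sqrt{dm}\,\log d\big).$$

*Proof of Proposition 4 in case (G).* If $\delta<d^{-1/6}$, cover the whole cell. Otherwise note that $\operatorname{tr}E(x)\le d^{2/3}$, by Lemma 5 and $\|g\|^2\le1+\tau$. So $E(x)$ has at most $m=3d^{5/6}$ eigenvalues above $\delta/3$. If $V_Q(x)\ge\delta$, Lemma 6 shows that at most $m$ eigenvalues of $M_F(x)$ are below $\delta/3$. Apply Lemma 7, noting that $\sqrt{dm}\log d\le Cd$. ∎

## 4. Curvature forces thinness: proof of Lemma 7

For a power series $f(z)=\sum_\beta c_\beta z^\beta$ on $\mathbb R^d$ with coefficients in a Euclidean space, put
$$\|f\|_t^2=\sum_\beta|c_\beta|^2\,\beta!\,t^{-|\beta|}.$$
Matrix coefficients carry the Hilbert–Schmidt norm.

Let $H_t$ be the reproducing kernel Hilbert space of $e^{-t|x-y|^2/2}$, with feature map $\Phi^t$. It has the standard orthonormal basis $e_\beta(y)=\sqrt{t^{|\beta|}/\beta!}\;y^\beta e^{-t|y|^2/2}$. So for each $x$, the elements of $H_t$ are exactly the functions $y\mapsto f(y-x)e^{-t|y-x|^2/2}$ with $f$ scalar and $\|f\|_t<\infty$, and their norm is $\|f\|_t$.

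The following bounds are read off from the coefficients:
$$\|\nabla f\|_2\le\|f\|_1,\qquad\|z_jf\|_2\le\|f\|_1,\qquad\|\nabla f\|_4\le\sqrt2\,\|f\|_2,\tag{3}$$
$$\|f\|_t\le(s/t)^{j/2}\|f\|_s\quad\text{if }t\ge s\text{ and }f\text{ has no terms of degree below }j.\tag{4}$$

The next proof uses the square-root measurement of quantum hypothesis testing [9].

**Lemma 8 (decoding).** Let $X$ be a nonempty finite subset of a ball of radius $r$, and let $f$ map $X$ to a Euclidean space. Suppose that for all $x,y\in X$,
$$f(x)-f(y)=g_x(y-x)+h_y(x-y),\qquad\|g_x\|_t\le b,\quad\|h_y\|_t\le b .$$
Then for some $y\in X$,
$$\#\{x\in X:|f(x)-f(y)|\le3b\}\ge\tfrac1{64}|X|\,e^{-2r\sqrt{td}} .$$

*Proof.* Let $N=|X|$. Let $L:\mathbb R^X\to H_t$ have columns $\Phi^t_x/\sqrt N$. Put $K=L^*L$, which is invertible, and write $L=O\sqrt K$ with $O$ an isometry. The numbers $\omega_{xy}=((\sqrt K)_{xy})^2$ form a probability distribution on $X\times X$. Its marginals are uniform, because $K_{xx}=1/N$.

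*Under $\omega$, the values $f(x)$ and $f(y)$ are close.* First let $f$ be scalar, and regard it as a diagonal matrix. The commutator $[f,K]$ has entries $(f(x)-f(y))K_{xy}$. The term $g_x(y-x)K_{xy}$ is the inner product of column $y$ of $L$ with a vector that depends only on $x$ and has norm $\|g_x\|_t/\sqrt N$. The term involving $h_y$ is analogous. Hence
$$[f,K]=G_1\sqrt K+\sqrt K\,G_2,\qquad\|G_1\|_{\rm HS}^2\le\frac1N\sum_x\|g_x\|_t^2,\quad\|G_2\|_{\rm HS}^2\le\frac1N\sum_y\|h_y\|_t^2 .$$
Pass to an eigenbasis of $K$, and divide entry $(i,j)$ by $\sqrt{\lambda_i}+\sqrt{\lambda_j}$. This shows that each entry of $[f,\sqrt K]$ is a convex combination of the corresponding entries of $G_1$ and $G_2$. So $\|[f,\sqrt K]\|_{\rm HS}^2\le\|G_1\|_{\rm HS}^2+\|G_2\|_{\rm HS}^2$. Summing over the coordinates of a general $f$ gives
$$\sum_{x,y}\omega_{xy}|f(x)-f(y)|^2\le2b^2.\tag{5}$$

*The distribution $\omega$ is spread out.* Let $Z=\operatorname{tr}\sqrt K$, the nuclear norm of $L$. Centre the ball at $0$. Splitting $L$ into its rows in the basis $e_\beta$ gives $Z\le\sum_\beta(\frac1N\sum_xe_\beta(x)^2)^{1/2}$. For $\theta\in(0,1)$, Cauchy–Schwarz gives
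$$Z^2\le\Big(\sum_\beta\theta^{|\beta|}\Big)\frac1N\sum_x\sum_\beta\theta^{-|\beta|}e_\beta(x)^2\le(1-\theta)^{-d}e^{tr^2(1-\theta)/\theta}.$$
Choosing $\theta/(1-\theta)=r\sqrt{t/d}$ gives $Z^2\le e^{2r\sqrt{td}}$.

Call a pair *good* if $|f(x)-f(y)|\le3b$ and both $(\sqrt K)_{xx}$ and $(\sqrt K)_{yy}$ are at most $4Z/N$. By (5) and Markov's inequality, good pairs have mass at least $1-\frac29-\frac14-\frac14\ge\frac14$. Each has $\omega_{xy}\le(\sqrt K)_{xx}(\sqrt K)_{yy}\le16Z^2/N^2$. So there are at least $N^2/(64Z^2)$ good pairs, and the claim follows by averaging over $y$. ∎

*Proof of Lemma 7.* Write $M=M_F$, and define
$$U(x,y)=e^{|x-y|^2/2}\langle\Phi_x,F\Phi_y\rangle,\qquad G=\nabla_xU,\qquad J=(\partial_{x_i}\partial_{y_j}U)_{i,j}.$$
Then $U$ is symmetric, $J(x,y)=J(y,x)^\top$ and $J(x,x)=M(x)$.

Since $\|F\Phi_x\|\le1$, we have $\|U(x,x+\cdot)\|_1\le1$. Also
$$G_i(x,x+z)=e^{|z|^2/2}(F\partial_i\Phi_x)(x+z)-z_iU(x,x+z),$$
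and $\|\partial_i\Phi_x\|=1$. By (3) and symmetry,
$$\|G(y+\cdot,y)\|_2\le1,\qquad\|G(x,x+\cdot)\|_2\le2\sqrt d,\qquad\|J(x,x+\cdot)\|_4\le3\sqrt d.\tag{6}$$
In particular $|G(x,x)|\le1$.

Let $20/\delta\le r\le\sqrt d$ and $a=r/\sqrt d$. Let $X\subset S$ be nonempty, lie in a ball of radius $r$, and have pairwise distances greater than $r/2$. We bound $|X|$ by using Lemma 8 twice.

*Step 1: make $M$ nearly constant.* Write
$$M(x)-M(y)=[M(x)-J(x,y)]+[J(x,y)-M(y)].$$
By (4) and (6), Lemma 8 applies with $t=4/a$ and $b=3\sqrt{ad}$. We obtain $y_0\in X$ and $X'\subset X$ such that
$$|X|\le64e^{4d\sqrt a}|X'|,\qquad\|M(x)-M(y_0)\|_{\rm HS}\le9\sqrt{ad}\quad(x\in X').$$

*Step 2: decode the location.* Let $N_0$ invert $M(y_0)$ on its eigenspaces with eigenvalue at least $\delta$, and vanish on the others. Then $\|N_0\|\le1/\delta$, and
$$\|N_0M(x)-I\|_{\rm HS}\le\eta\sqrt d\quad(x\in X'),\qquad\eta:=\sqrt{m/d}+9\sqrt a/\delta .$$
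We have $x-y=g_x(y-x)+h_y(x-y)$, where
$$g_x(z)=N_0G(x,x+z)-z,\qquad h_y(z)=-N_0G(y+z,y).$$
The linear part of $g_x$ is $(N_0M(x)-I)z$. Treat the constant, linear and higher terms of $g_x$ separately. For $t\ge2$, (4) and (6) show that $\|g_x\|_t$ and $\|h_y\|_t$ are at most
$$b=\frac1\delta+\eta\sqrt{\frac dt}+\frac{4\sqrt d}{\delta t}.$$
Take $t=(20\eta/a)^2$, which exceeds $2$. Each of the three terms is then at most $r/20$, so $3b<r/2$. Apply Lemma 8 to $X'$ with $f(x)=x$. The set it produces is a single point, so $|X'|\le64e^{40\eta d}$. Since $d\sqrt a\ge1$, altogether
$$\log|X|\le C\big(\sqrt{dm}+d\sqrt a/\delta\big).\tag{7}$$

Taking $X$ maximal, (7) also bounds the logarithm of the number of balls of radius $r/2$ needed to cover $S$ within a ball of radius $r$.

*Step 3: sum over scales.* Start with a ball of radius $\sqrt d$ containing the cell, and halve the radius until it is at most $1$. At radii in $[20/\delta,\ \delta^2\sqrt d]$ use (7). These bounds sum to at most $C\sqrt{dm}\log d+Cd$. There are $O(\log(1/\delta))$ other radii, and each contributes at most $d\log5$. ∎

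## 5. A balancing lemma with adaptive offsets

An *offset rule* consists of functions $c_i=c_i(\eta_{i+1},\dots,\eta_n)\in[-\frac12,\frac12]$ for $1\le i\le n$. A vector $\eta\in\mathbb R^n$ *obeys* the rule if $\eta_i-c_i\in\{\pm1\}$ for all $i$. Exactly $2^n$ vectors obey a given rule.

The next lemma adds offsets to the splitting argument of Karingula and Lovett [8], which simplifies the argument of Guo, Fang and Lu [7].

**Lemma 9.** Let $P$ be a probability density on $\mathbb R^N\times\{0,1\}^m$ with finite first moment and mean $z$. Let $v_1,\dots,v_n\in\mathbb R^N\times\{0\}^m$ satisfy $\|P-P(\cdot-6v_i)\|_{L^1}\le1/3$. Then every offset rule is obeyed by some $\eta$ with
$$z+\sum_i\eta_iv_i\in\operatorname{conv}\{P>0\}.$$

*Proof.* We use induction on $n$, for all $m$ at once. For $n=0$, the mean of a distribution in finite dimension lies in the convex hull of any set of full measure.

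For $n\ge1$, put $v=v_1$ and define a density with one more bit:
$$P'(y,0)=\tfrac12\max\{P(y+3v),P(y-3v)\},\qquad P'(y,1)=\tfrac12\min\{P(y+3v),P(y-3v)\}.$$
Sorting a pair of numbers is a contraction in $\ell_1$, so $P'$ satisfies the hypothesis for $v_2,\dots,v_n$. Its mean is $(z,b)$ with $b\ge5/12$.

By induction there are $\eta_2,\dots,\eta_n$ obeying the rule such that $(z',b)$ is a convex combination of points of $\{P'>0\}$, where $z'=z+\sum_{i\ge2}\eta_iv_i$. In this combination the points $(y,1)$ have total weight $b$, and for them both points $y\pm3v$ lie in $\{P>0\}$. For the points $(y,0)$, at least one of $y\pm3v$ does.

Hence $z'+sv\in\operatorname{conv}\{P>0\}$ for all $s$ in an interval $[s_0-3b,s_0+3b]$ with $|s_0|\le3(1-b)$. This interval has length greater than $2$ and meets $[-\frac12,\frac12]\subset[c_1-1,c_1+1]$. So it contains $c_1-1$ or $c_1+1$, and we take this value as $\eta_1$. ∎

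We construct a suitable $P$ by bounding its Fisher information. The use of Fisher information in discrepancy goes back to Smirnov and Vershynin; see the account in [8].

**Lemma 10.** Let $v_1,\dots,v_n$ lie in a real Hilbert space, and let $\mathcal A$ be a countable family of vectors with $0<\|a\|\le1$. Suppose that
$$\|v_i\|^2+4\sum_{a\in\mathcal A}e^{-1/(2\|a\|^2)}\langle v_i,a\rangle^2\le25\qquad\text{for all }i.\tag{8}$$
Then every offset rule is obeyed by some $\eta$ with $|\langle\sum_i\eta_iv_i,a\rangle|\le250$ for all $a\in\mathcal A$.

*Proof.* There are finitely many candidates $\eta$, so we may assume that $\mathcal A$ is finite and that the space is $\mathbb R^N$.

Let $h(s)=1$ for $|s|\le1$, $h(s)=\cos^2(|s|-1)$ for $1<|s|<1+\pi/2$, and $h(s)=0$ otherwise. This function is even and log-concave, and $h'$ is Lipschitz. On the transition region, $-h\,(\log h)''=2$. Define
$$P(y)\propto e^{-|y|^2/2}\prod_{a\in\mathcal A}h(\langle y,a\rangle),$$
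and let $P_a$ be the probability density obtained by omitting the factor for $a$.

By Prékopa's theorem [10], marginals of log-concave functions are log-concave. So under $P_a$, the density of $\langle y,a\rangle$ is the $N(0,\|a\|^2)$ density times an even log-concave function. Such a function is nonincreasing in $|s|$. Hence
$$p_a:=P_a(|\langle y,a\rangle|>1)\le\Pr(|N(0,\|a\|^2)|>1)\le\min\{\tfrac12,\ e^{-1/(2\|a\|^2)}\}.$$
It follows that $\mathbb E_P[-(\log h)''(\langle y,a\rangle)]\le2p_a/(1-p_a)\le4p_a$.

Let $v=v_i$. Since $\int\partial_v^2P=0$,
$$\int_{P>0}\frac{(\partial_vP)^2}{P}=\mathbb E_P[-\partial_v^2\log P]\le\|v\|^2+4\sum_ap_a\langle v,a\rangle^2\le25 .$$
By Cauchy–Schwarz, $\|\partial_vP\|_{L^1}\le5$. So Lemma 9 applies to the vectors $v_i/90$, with $z=0$. On $\operatorname{conv}\{P>0\}$ we have $|\langle y,a\rangle|\le1+\pi/2$, and $90(1+\pi/2)<250$. ∎

## 6. Proof of Theorem 1

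### Step 1: add a constant feature

To control $\sum_i\sigma_i$, we use the features $\psi_p=(\Psi_p,1)\in\mathcal H\oplus\mathbb R$, which satisfy $\|\psi_p\|^2\le3$. Identify $q_x$ with $(q_x,0)$. Define $W^+$ and $V_Q^+$ as in Section 3, with $\psi_p$ in place of $\Psi_p$. We claim that
$$\mathcal N(\{V_Q^+\ge\delta\})\le\delta^{-Cd}.\tag{9}$$

The matrix $Y^*Y$ changes by a matrix of rank one. So on $\mathcal H$ the operator $W^+-W$ has rank at most one and norm at most one. Hence
$$\sqrt{V_Q^+(x)}\le\sqrt{V_Q(x)}+|\langle\xi,\Phi_x\rangle|$$
for some $\xi\in H$ with $\|\xi\|\le1$.

Suppose that $m$ points satisfy $|\langle\xi,\Phi_x\rangle|\ge\sqrt\delta/2$ and have pairwise kernel values at most $\delta/8$. Summing their features with suitable signs gives $m^2\delta/4\le m+m^2\delta/8$, so $m\le8/\delta$. By Lemma 3(a), the set $\{x:|\langle\xi,\Phi_x\rangle|\ge\sqrt\delta/2\}$ is therefore covered by $8/\delta$ balls of radius $(8/\delta)^B$. Together with Proposition 4 at level $\delta/4$, this proves (9).

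### Step 2: order the points

Write $\psi_j=\psi_{p_j}$. For an index set $\mathcal J$, put
$$T_{\mathcal J}=\Lambda^{-1}\sum_{j\in\mathcal J}\psi_j\otimes\psi_j,\qquad R_{\mathcal J}=(I+T_{\mathcal J})^{-1}.$$
Start with all indices, and repeatedly delete from the current set $\mathcal J$ an index $j$ minimizing $\langle\psi_j,R_{\mathcal J\setminus\{j\}}\psi_j\rangle$. Relabel so that the indices are deleted in the order $n,n-1,\dots,1$. With $[i]=\{1,\dots,i\}$, put
$$r_i=R_{[i-1]}\psi_i,\qquad s_i=\langle\psi_i,r_i\rangle\in[0,3].$$
The operator $R_{\mathcal J}$ decreases as $\mathcal J$ grows. This and the deletion rule give
$$s_b\le\langle\psi_i,R_{[b]\setminus\{i\}}\psi_i\rangle\le s_i\qquad(i\le b).\tag{10}$$

Define $\alpha^{(i)}\in\mathbb R^n$ by $\alpha^{(i)}_j=\langle\psi_j,r_i\rangle/\Lambda$ for $j<i$, and $\alpha_j^{(i)}=0$ otherwise. The equation $(I+T_{[i-1]})r_i=\psi_i$ gives
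$$r_i=\psi_i-\sum_{j<i}\alpha_j^{(i)}\psi_j,\qquad\|r_i\|^2+\Lambda|\alpha^{(i)}|^2=s_i\le3.\tag{11}$$

### Step 3: the residuals lie in a thin ellipsoid

Fix $\ell\ge1$ and put $L=8^\ell$. Group the indices by the value of $\lfloor Ls_i\rfloor$. Let $\mathcal B_\ell$ consist of the largest index of each group, so that $|\mathcal B_\ell|\le4L$.

Let $i$ belong to the group with largest index $b$, and put $R'=R_{[b]\setminus\{i\}}$. Since $0\preceq R_{[i-1]}-R'\preceq I$, (10) gives
$$\|(R_{[i-1]}-R')\psi_i\|^2\le s_i-s_b\le1/L .$$
Also $(I+T_{[b]})R'\psi_i=\theta\psi_i$, where $\theta=1+\langle\psi_i,R'\psi_i\rangle/\Lambda\le2$. Thus
$$r_i=(R_{[i-1]}-R')\psi_i+\theta R_{[b]}\psi_i .$$
Since $\psi_i\otimes\psi_i\preceq\Lambda T_{[b]}$, for every $i$ we obtain
$$r_i\otimes r_i\preceq\Theta_\ell:=\frac2LI+8\Lambda\sum_{b\in\mathcal B_\ell}R_{[b]}T_{[b]}R_{[b]} .$$
Equivalently, $\langle r_i,\Theta_\ell^{-1}r_i\rangle\le1$.

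Put $\ell_0=\lceil\log_2d\rceil$, and define the boundedly invertible operator
$$\Gamma=\Big(I+\sum_{\ell=1}^{\ell_0}2^{-\ell}\Theta_\ell^{-1}\Big)^{-1}.$$
Then
$$\|\Gamma^{-1/2}r_i\|^2\le4,\qquad\Gamma\preceq I,\qquad\Gamma\preceq2^\ell\Theta_\ell\quad(\ell\le\ell_0).\tag{12}$$

**Claim.** For every $\ell\ge1$, every cell has a $4\cdot2^{-\ell}$-net of size at most $e^{Cd\ell}$ in the pseudometric $\|\Gamma^{1/2}(q_x-q_y)\|$.

First let $\ell\le\ell_0$, and put $\delta=1/(32\Lambda L^2)$. If $V^+_{[b]}(x)<\delta$ for all $b\in\mathcal B_\ell$, then (12) gives
$$\|\Gamma^{1/2}q_x\|^2\le2^\ell\,(2/L+32\Lambda L\delta)=3\cdot4^{-\ell}.$$
So one net point serves all such $x$. By (9), the rest of the cell is covered by $4L\delta^{-Cd}\le e^{C'd\ell}$ unit balls. If instead $\ell>\ell_0$, the whole cell is covered by $(1+\sqrt d)^d\le e^{d\ell}$ unit balls.

In both cases, cover each unit ball by $e^{Cd\ell}$ sets of diameter $2^{-B\ell}$. By Lemma 3(a) and $\Gamma\preceq I$, these sets have diameter at most $2^{-\ell}$ in the pseudometric. This proves the claim.

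### Step 4: chaining

Chaining was applied to kernel discrepancy in [5]. For a point $x$, let $x_\ell$ be a nearest point of the level-$\ell$ net of its cell. Put
$$u_0(x)=0,\qquad u_\ell(x)=\iota\,\Phi^{2^{-\ell}}_{x_\ell}\quad(\ell\ge1),$$
using the vectors from Lemma 3(b). Then $\|\Gamma^{1/2}(q_x-u_\ell(x))\|\le5\cdot2^{-\ell}$ for all $\ell\ge0$.

Call $\lambda=u_\ell(x)-u_{\ell-1}(x)$ a *link of level $\ell$*. It satisfies $\|\Gamma^{1/2}\lambda\|\le15\cdot2^{-\ell}$. Each cell gives at most $e^{C_1d\ell}$ links of level $\ell$. By Lemma 3(b), applied with $h$ equal to $\iota^*$ of the first component of $r_i$,
$$\sum_{\text{links }\lambda\text{ of level }\ell}\langle r_i,\lambda\rangle^2\le12\cdot2^{Bd\ell}e^{C_1d\ell}.\tag{13}$$
This sum runs over all cells of $\mathbb R^d$.

We apply Lemma 10 in $(\mathcal H\oplus\mathbb R)\oplus\mathbb R^n$ to the vectors
$$v_i=\big(\Gamma^{-1/2}r_i,\ \sqrt\Lambda\,\alpha^{(i)}\big),$$
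which satisfy $\|v_i\|^2\le7$ by (11) and (12). The family $\mathcal A$ has three parts:

1. the vectors $(0,e_j)$, for $1\le j\le n$;
2. the vector $(\Gamma^{1/2}e,0)$, where $e=(0,1)\in\mathcal H\oplus\mathbb R$;
3. the vectors $(\Gamma^{1/2}\lambda/b_\ell,0)$ for all nonzero links $\lambda$ of level $\ell\ge1$, where $b_\ell=15\,C_2\,2^{-\ell}\sqrt{d\ell}$ and $C_2\ge1$.

By (11), each of the first two parts contributes at most $12e^{-1/2}<8$ to the left side of (8). By (13), the third part contributes at most
$$48\sum_{\ell\ge1}b_\ell^{-2}\,2^{Bd\ell}e^{C_1d\ell}e^{-C_2^2d\ell/2}.$$
This is at most $1$ if $C_2$ is large enough, depending only on $k$. So (8) holds.

### Step 5: recover the signs

Use the offset rule in which $c_j$ is $\sum_{i>j}\eta_i\alpha_j^{(i)}$ clipped to $[-\frac12,\frac12]$. Let $\eta$ be given by Lemma 10.

The first part of $\mathcal A$ gives $|\sum_{i>j}\eta_i\alpha^{(i)}_j|\le250/\sqrt\Lambda=1/4$, so no clipping occurs. Hence
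$$\sigma_j:=\eta_j-\sum_{i>j}\eta_i\alpha_j^{(i)}\in\{\pm1\},$$
and (11) gives
$$\sum_i\eta_ir_i=\sum_j\sigma_j\psi_j .$$

The second part of $\mathcal A$ now gives $|\sum_j\sigma_j|\le250$. Since $q_x$ is the sum of its links, the third part gives, for every $x\in\mathbb R^d$,
$$\Big|\sum_j\sigma_jk(x-p_j)\Big|=\Big|\Big\langle\sum_i\eta_ir_i,\ q_x\Big\rangle\Big|\le250\sum_{\ell\ge1}b_\ell\le C\sqrt d .$$
Finally, flip at most $125$ signs to obtain $|\sum_j\sigma_j|\le1$. This changes the last sum by at most $250$. ∎

## 7. Proof of Theorem 2

**Upper bounds.** We use the standard halving argument. Let $|P|=n\ge2$, and take signs from Theorem 1 with $\sum\sigma_i\in\{0,1\}$. The set $Q$ of points with sign $+1$ has size $\lceil n/2\rceil\le2n/3$, and
$$\mathrm{KDE}_Q-\mathrm{KDE}_P=\frac{\sum_i\sigma_ik(\cdot-p_i)-(\sum_i\sigma_i)\,\mathrm{KDE}_P}{2|Q|}.$$
The sup norm of this difference is at most $C\sqrt d/n$. Repeat while the current size exceeds $3C\sqrt d/\varepsilon$. The errors are dominated by a geometric series with sum $\varepsilon$. So $s_k(d,\varepsilon)=O(\sqrt d/\varepsilon)$.

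For a uniformly random subset $Q$ of size $m$, we have $\mathbb E\|\mathrm{KDE}_Q-\mathrm{KDE}_P\|_H^2\le1/m$. Since $\|\cdot\|_\infty\le\|\cdot\|_H$, this gives the known bound $s_k(d,\varepsilon)\le\lceil\varepsilon^{-2}\rceil$.

**Lower bound.** This bound is due to Phillips and Tai [2]. We include a short proof. Put $c_0=\int te^{-2t}\nu(dt)>0$. Given $c\in\mathbb R^d$, choose $x\in\{\pm d^{-1/2}\}^d$ with $c_ix_i\ge0$ for all $i$. Then
$$\sum_ic_i\,[k(x-e_i)-k(-x-e_i)]=\sum_i|c_i|\int2e^{-2t}\sinh(2t/\sqrt d)\,\nu(dt).$$
Therefore
$$\Big\|\sum_ic_ik(\cdot-e_i)\Big\|_\infty\ge\frac{2c_0}{\sqrt d}\sum_i|c_i|.\tag{14}$$
Taking $c\in\{\pm1\}^d$ shows that the order in Theorem 1 is optimal.

Suppose first that $d\le(c_0/(3\varepsilon))^2$. Let $P$ consist of $\lfloor c_0/(3\varepsilon\sqrt d)\rfloor$ widely separated translates of $\{e_1,\dots,e_d\}$. Its size $n$ satisfies
$$\frac{c_0\sqrt d}{6\varepsilon}\le n\le\frac{c_0\sqrt d}{3\varepsilon}.$$
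If $|Q|\le n/2$, then $Q$ omits at least $d/2$ points of some translate. Each omitted point has coefficient $1/n$ in $\mathrm{KDE}_P-\mathrm{KDE}_Q$. By the proof of (14), this translate contributes an error of at least $c_0\sqrt d/n\ge3\varepsilon$ at a nearby query point. The other translates contribute less than $\varepsilon$ there, if they are far enough apart. So every $\varepsilon$-coreset has more than $n/2$ points.

For larger $d$, use the same construction in dimension $\lfloor(c_0/(3\varepsilon))^2\rfloor$ to obtain $\Omega(\varepsilon^{-2})$. If that number is zero, the trivial bound $s_k\ge1$ suffices. ∎
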